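\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Cotor}{\operatorname{Cotor}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
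\newcommand{\fg}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title[Vanishing of the Gerstenhaber bracket]{Finite generation and the vanishing of the Gerstenhaber bracket on $\Ext$ and $\Cotor$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cC$ be a finite tensor category in characteristic zero, not necessarily braided. We prove that if the Drinfeld centre of $\cC$ has finitely generated cohomology, as the Etingof--Ostrik conjecture predicts, then the dg Lie algebra computing $\Ext_\cC(\one,\one)$ is homotopy abelian. In particular, the Gerstenhaber bracket vanishes. For a finite-dimensional Hopf algebra whose double has finitely generated cohomology, this applies to both $\Ext$ and $\Cotor$, and it shows that the scheme of Hopf $2$-cocycles is smooth. The proof deforms the regular module category into a smooth and proper one and then uses the noncommutative Cartan calculus of the latter.
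\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Aims and objectives}

The groups $\Ext$ and $\Cotor$ over a Hopf algebroid are Gerstenhaber algebras, and each plays the part of the multivector fields in a noncommutative calculus. For $\Cotor$ this is developed by Kowalzig in \cite{Ko1,Ko2}, where enveloping algebras of Lie--Rinehart algebras give back the Schouten bracket and the classical Cartan calculus. It is natural to ask what these structures are for finite quantum groups, that is, for finite-dimensional Hopf algebras and, more generally, for finite tensor categories.

In characteristic zero, no nonzero bracket seems to have been found there. The bracket vanishes for Drinfeld doubles, by work of Farinati--Solotar and Taillefer (see \cite{FaSo} and the account in \cite{KaWi}), and for braided categories, by work of Hermann \cite{He}. Karada\u{g} and Witherspoon \cite{KaWi} record the non-braided case as an open question and prove vanishing for quantum elementary abelian groups. The bracket is the first obstruction to deforming Drinfeld twists and module categories, so one would also like to know whether the higher obstructions vanish.

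Our objective is to show that both vanishing statements follow from the finite generation conjecture of Etingof and Ostrik \cite[Conj.~2.18]{EO}. The mechanism is the one behind the Bogomolov--Tian--Todorov theorem for Calabi--Yau manifolds. In a calculus one has
\[
\mathcal L_\varphi=[B,\iota_\varphi],\qquad \iota_{\{\varphi,\psi\}}=[\iota_\varphi,\mathcal L_\psi],
\]
so the bracket is zero as soon as $B$ is zero and contraction is faithful. Our task is to produce calculi with these two properties.

\subsection{Main results}

Let $k$ be algebraically closed of characteristic zero. Following \cite{NePl}, we say that a finite tensor category over $k$ is of \emph{finite type} if $\Ext^\bullet(\one,\one)$ is a finitely generated algebra and every $\Ext^\bullet(\one,X)$ is a finitely generated module over it. The Etingof--Ostrik conjecture says that this always holds.

The groups $\Ext_\cC^\bullet(\one,\one)$ are computed by the endomorphism operad of a suitable algebra $\Lambda$, which we call a \emph{model} of $\cC$ (Definition~\ref{model}). Write $\fg_\Lambda$ for its dg Lie algebra. The cobar complex of a Hopf algebra is an example.

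\begin{theorem}\label{main}
Let $\cC$ be a finite tensor category over $k$ whose Drinfeld centre is of finite type. For every model $\Lambda$ of $\cC$, the dg Lie algebra $\fg_\Lambda$ is homotopy abelian. In particular, the Gerstenhaber bracket on $\Ext^\bullet_\cC(\one,\one)$ is zero.
\end{theorem}

In \S\ref{hopf} we deduce:

\begin{cor}\label{corhopf}
Let $H$ be a finite-dimensional Hopf algebra over $k$ such that the modules over its Drinfeld double form a category of finite type.
\begin{enumerate}
\item The Gerstenhaber brackets on $\Ext^\bullet_H(k,k)$ and $\Cotor^\bullet_H(k,k)$ are zero.
\item The schemes of Hopf $2$-cocycles and of Drinfeld twists of $H$ are smooth.
\item For each $n$, the number $\dim\Ext^n_{H^\sigma}(k,k)$ is a locally constant function of the $2$-cocycle $\sigma$.
\end{enumerate}
\end{cor}

We do not prove the Etingof--Ostrik conjecture, so for arbitrary $\cC$ our answer is conditional on it. The hypothesis is, however, Morita invariant and known in many cases. Theorem~\ref{main} thus applies unconditionally to every category Morita equivalent to one of the following:
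\begin{itemize}
\item the modules over a finite-dimensional pointed Hopf algebra with abelian group of grouplikes and braiding of Cartan, standard or super type \cite[\S1.3]{AAPW} (the remaining diagonal types are treated or announced there as well);
\item a braided category of finite type which is nondegenerate or has odd Frobenius--Perron dimension \cite{NePl}.
\end{itemize}
Characteristic zero is essential. In characteristic $p$, the double of a restricted enveloping algebra $u(\mathfrak l)$ has finitely generated cohomology \cite{Ne}, but $\Cotor^1_{u(\mathfrak l)}(k,k)$ is the Lie algebra $\mathfrak l$.

The proof has three parts. In \S\ref{deform} we deform the regular module category of $\cC$ along central cohomology classes of a large degree $N$. This gives a smooth dg algebra $U$ over a polynomial ring, whose Hochschild cohomology detects $\Ext^n_\cC(\one,\one)$ for $n\le N-2$ and whose Serre functor has finite order. The construction is modelled on the $A_\infty$-description of matrix factorisations \cite{Dy}; compare also the integrable Hopf algebras of \cite{NePe}, where $N=2$.

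In \S\ref{frob} we show that the generic fibre of $U$ is smooth, and that the Hodge-to-de Rham spectral sequence degenerates for smooth and proper $2$-periodic dg algebras. Generic smoothness for noncommutative resolutions is due to Rennemo, Segal and Van den Bergh \cite{RSV}. Degeneration was conjectured in \cite{KS} and proved by Kaledin \cite{Kal} over an ungraded field. We know no reference for the periodic versions that we need (degeneration is still taken as a hypothesis in \cite[\S6.1]{Ch}), so we prove them. Our method builds on Mathew's use of topological Hochschild homology \cite{Ma}.

In \S\ref{calc} the Cartan calculus finishes the proof. For Calabi--Yau categories this step goes back to Katzarkov, Kontsevich and Pantev \cite{KKP}. We use the period map formulation of \cite{FiMa,Iw}.

\subsection{Notation and conventions}

For tensor categories we follow \cite{EGNO}. Tensor products and duals of dg modules are derived, except in explicit cochain formulas. A graded commutative ring is regarded as a dg ring with zero differential, and hence as an $\mathbb E_\infty$-ring. A dg $R$-algebra $\cA$ is \emph{proper} if it is perfect over $R$, and \emph{smooth} if it is perfect over $\cA\otimes_R\cA^\op$. We write $\cA^*=\Hom_R(\cA,R)$, and $C^\bullet(\cA/R)$, $C_\bullet(\cA/R)$ for the normalised Hochschild complexes.

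A \emph{periodic field} is a ring $K=\ell[w^{\pm1}]$, where $\ell$ is a field and $w$ has homological degree $2$. The dimension of a complex over a graded field is the dimension of its homology as a graded module.

\section{Finite tensor categories and operads with multiplication}

\subsection{Models}

\begin{dfn}\label{model}
A \emph{model} of $\cC$ is an algebra $\Lambda$ in a finite tensor category $\cC_0$ such that $\Lambda$ is projective as an object, its modules form an indecomposable exact module category, and $\cC$ is monoidally equivalent to the category of $\Lambda$-bimodules in $\cC_0$.
\end{dfn}

The spaces
\[
\cO_\Lambda(n)=\Hom_{\cC_0}(\Lambda^{\otimes n},\Lambda)
\]
form an operad with multiplication. Its normalised cochains, shifted by one, form the dg Lie algebra $\fg_\Lambda$; see \cite[App.~B]{Ko2} for the formulas.

A $\Lambda$-module $Y$ is a summand of $Y\otimes\Lambda$ in $\cC_0$ and is therefore a projective object of $\cC_0$. It follows that every free bimodule $\Lambda\otimes X\otimes\Lambda$ is projective. The bar resolution then gives
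\[
H^n(\cO_\Lambda)=\Ext^n_\cC(\one,\one).
\]
The functor $X\mapsto\Lambda\otimes X$ identifies the centres of $\cC_0$ and $\cC$ \cite{Sch,EO}. We denote both by $\cZ$.

\begin{example}\label{trivmodel}
Let $P$ be a projective generator of $\cC$. Then $\Lambda=P\otimes P^*$ is a model in $\cC_0=\cC$, the equivalence being $X\mapsto P\otimes X\otimes P^*$. By adjunction,
\[
\cO_\Lambda(n)=\Hom\big((P^*\otimes P)^{\otimes(n+1)},\one\big).
\]
\end{example}

\begin{example}\label{hopfmodel}
A finite-dimensional Hopf algebra $H$, regarded as an algebra in $H$-comodules, is a model of the category of $H$-modules. Here $\cO_H(n)=(H^*)^{\otimes n}$ is the cobar operad of $H^*$ used in \cite{Ko1,Ko2}. It computes $\Cotor_{H^*}(k,k)=\Ext_H(k,k)$.
\end{example}

The proof of Proposition~\ref{propU}(i) will show that, for any model, the bracket is the restriction of Gerstenhaber's along the usual embedding of $\Ext_\cC(\one,\one)$ into Hochschild cohomology. So it is the bracket studied in \cite{FaSo,KaWi,SW}.

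\subsection{Homotopy abelian dg Lie algebras}

A dg Lie algebra is \emph{homotopy abelian} if it is quasi-isomorphic to an abelian one. Equivalently, all brackets of its minimal $L_\infty$-model vanish.

\begin{lemma}\label{abelian}
In characteristic zero, the following hold.
\begin{enumerate}
\item If every nonzero class in $H(\fg)$ has nonzero image under some $L_\infty$-morphism from $\fg$ to a homotopy abelian dg Lie algebra, then $\fg$ is homotopy abelian.
\item The homotopy fibre of a dg Lie morphism that is injective on cohomology is homotopy abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
Pass to minimal models. If $l_r$ is the nonzero bracket of least arity on $H(\fg)$, then every $L_\infty$-morphism $f$ to an abelian target satisfies $f_1l_r=0$. This proves (1). Part (2) is \cite[Lem.~2.1]{IaMa}.
\end{proof}

\section{Deformations along the cohomology of the centre}\label{deform}

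Fix a model $\Lambda$ of $\cC$ and assume that $\cZ$ is of finite type. Choose an even $N>2$ and classes $t_1,\dots,t_d\in\Ext^N_\cZ(\one,\one)$ such that every $\Ext_\cZ(\one,X)$ is finitely generated over $k[t_1,\dots,t_d]$. Replacing the $t_i$ by powers, we can make $N$ as large as we like. Put
\[
\mathsf B=k[u_1,\dots,u_d],\qquad \fm=(u_1,\dots,u_d),
\]
with each $u_i$ of homological degree $N-2$.

Let $G$ be a projective generator of the left $\Lambda$-modules in $\cC_0$, so that $P=G\otimes\Lambda$ is a projective generator of $\cC$. The functors
\begin{align*}
\Phi(X)&=\Hom_\Lambda(G,G\otimes X) &&(X\in\cC_0),\\
\Psi(X)&=\Phi(\Lambda\otimes X)=\Hom_\cC(P,P\otimes X) &&(X\in\cZ)
\end{align*}
are exact, and composition makes them lax monoidal. Finally, let $Q$ be a projective generator of $\cZ$, put $\Gamma_0=Q\otimes Q^*$, and represent the $t_i$ by cocycles in $\fg_{\Gamma_0}$.

\subsection{An integral Maurer--Cartan element}

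We shall reduce modulo primes later, so the deformation must have bounded denominators.

\begin{lemma}\label{integral}
The operad $\cO_{\Gamma_0}$, its action on $\Psi(\Gamma_0)$ and the cocycles $t_i$ are defined over a finitely generated subring $O\subset k$ over which the cohomology of the operad is torsion free.
\end{lemma}

\begin{proof}
Write $\cZ$ as the category of modules over a finite-dimensional self-injective algebra $E$. The tensor product and $\Psi$ are exact, so they are given by finite-dimensional bimodules that are projective on the appropriate side. The constraints, the duality data of $Q$, the lax monoidal structure and the $t_i$ are given by finitely many matrices. All these data descend to a finitely generated $O$, on the category of $E_O$-modules that are finitely generated and projective over $O$.

Enlarging $O$, we may assume that tensor products of projectives are projective, that $Q^*\otimes Q\to\one$ is onto, and that $E_O$ is self-injective relative to $O$. By the formula in Example~\ref{trivmodel}, the operad then computes $\Ext_{E_O}(\one,\one)$.

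Let $L_j$ be the tensor product of the cones of $t_1,\dots,t_j$. Over $k$, each $\Ext(X,L_d)$ is finitely generated over $k[t]$ and killed by powers of the $t_i$, hence bounded. So $L_d$ is perfect. After enlarging $O$ it is perfect over $E_O$, and then $\Ext_{E_O}(\one,L_d)$ is a finitely generated $O$-module.

The quotient $\Ext(\one,L_{j-1})/t_j$ embeds in $\Ext(\one,L_j)$, up to a shift. Descending induction and the graded Nakayama lemma show that $\Ext_{E_O}(\one,\one)$ is finitely generated over $O[t]$. By generic freeness, it is free over $O$ after inverting one more element.
\end{proof}

\begin{lemma}\label{mc}
There is a Maurer--Cartan element
\[
m=\sum_{\alpha\ne0}u^\alpha m_\alpha,\qquad m_\alpha\in\cO_{\Gamma_0}\big(2+|\alpha|(N-2)\big),
\]
with linear part $\sum_i u_it_i$, whose coefficients are normalised and defined over $O$.
\end{lemma}

\begin{proof}
This is a $T^1$-lifting argument in the manner of \cite{Ra}. Suppose that $m$ solves the equation modulo $\fm^n$, where $n\geq2$. Then
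\begin{equation}\label{obs}
\delta m+\tfrac12\{m,m\}\equiv o \pmod{\fm^{n+1}}
\end{equation}
for a cocycle $o$ that is homogeneous of degree $n$ in the $u_i$. We have to show that $o$ is exact over $O$. By Lemma~\ref{integral}, it suffices to do so over $k$.

The element $m$ makes $\Gamma=\Gamma_0\otimes\mathsf B/\fm^n$ a strictly unital $A_\infty$-algebra in $\cZ$. Its Hochschild complex $C(\Gamma,\Gamma)$ is, up to shift, $\fg_{\Gamma_0}\otimes\mathsf B/\fm^n$ with differential $\delta_m=\delta+\{m,-\}$.

We claim that every $x\in\Ext^j_\cZ(\one,\one)$ lifts to the cohomology of this complex. Represent $x$ by a bounded complex $J$, a quasi-isomorphism $J\to\one$ and a chain map $J\to\one[j]$. The braiding makes $J\otimes\Gamma$ an $A_\infty$-bimodule, and we get chain maps
\[
C(\Gamma,\Gamma)\longleftarrow C(\Gamma,J\otimes\Gamma)\longrightarrow C(\Gamma,\Gamma)[j].
\]
The left one is a quasi-isomorphism modulo $\fm$, hence a quasi-isomorphism. Transporting the unit class from left to right gives the required lift.

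Multiplying these lifts by monomials shows that the $\fm$-adic spectral sequence of $C(\Gamma,\Gamma)$ degenerates. So $H(\fg_{\Gamma_0})\otimes\fm^{n-1}/\fm^n$ injects into its cohomology. Differentiating \eqref{obs} with respect to $u_i$ gives $\delta_m(\partial_im)\equiv\partial_io$ modulo $\fm^n$. Hence $\partial_i[o]=0$ for all $i$, and $[o]=0$ by Euler's identity.
\end{proof}

\subsection{The deformed algebra}

Lemma~\ref{mc} makes $\Gamma_0\otimes\mathsf B$ a strictly unital $A_\infty$-algebra over $\mathsf B$. From now on, $\Gamma$ denotes its unital enveloping dg algebra in $\operatorname{Ind}\cZ$, given by the bar--cobar construction. It is connective, free over $\mathsf B$ as a graded object, and quasi-isomorphic to $\Gamma_0\otimes\mathsf B$. The usual proof applies: filter by the number of factors $\Gamma_0/\one$ and use that $\otimes$ is exact. There is a quasi-isomorphism of dg algebras $\Gamma/\fm\Gamma\to\Gamma_0$. Put
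\[
U=\Psi(\Gamma),\qquad A=\Psi(\Gamma_0).
\]
Then $U\otimes_{\mathsf B}k\simeq A$. The algebra $A$ is the endomorphism algebra of the projective generator $P\otimes\Gamma_0$ of the $\Gamma_0$-modules in $\cC$. Hence its finite-dimensional modules form a category equivalent to $\cC$.

As an $A_\infty$-algebra, $U$ is equivalent to $A\otimes\mathsf B$ with the operations induced by $m$. In particular, $U$ is obtained by base change from a proper dg algebra over $O[u_1,\dots,u_d]$.

\begin{prop}\label{propU}
\leavevmode
\begin{enumerate}
\item[(i)] There is a dg Lie morphism $\fg_\Lambda\to C^\bullet(U/\mathsf B)[1]$. For every nonzero graded commutative $\mathsf B$-algebra $K$, the induced map
\[
\Ext^n_\cC(\one,\one)\to\HH^n(U\otimes_{\mathsf B}K/K)
\]
is injective for $n\le N-2$.
\item[(ii)] $U$ is smooth over $k$.
\item[(iii)] The bimodule $U^*=\Hom_{\mathsf B}(U,\mathsf B)$ is invertible and of finite order.
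\end{enumerate}
\end{prop}

\begin{proof}[Proof of {\rm(i)}]
For $\varphi\in\cO_\Lambda(n)$, use the half-braiding and the product of $\Gamma$ to form
\[
(\Lambda\otimes\Gamma)^{\otimes n}\longrightarrow\Lambda^{\otimes n}\otimes\Gamma^{\otimes n}\xrightarrow{\ \varphi\otimes\mathrm{mult}\ }\Lambda\otimes\Gamma .
\]
Applying $\Phi$ gives a cochain $\tilde\varphi$ of $U$ that commutes with the internal differential. The half-braiding is natural and $\Gamma$ is associative, so $\varphi\mapsto\tilde\varphi$ is a morphism of operads with multiplication. This gives the dg Lie morphism.

The same construction with $\Gamma_0$ gives cochains of $A$. These factor through the map from the bar resolution of $A$ to the image of the bar resolution of $\Lambda$ under the exact functor
\[
\cC\to A\text{-bimodules},\qquad Y\mapsto\Phi(Y\otimes\Gamma_0).
\]
So $\Ext_\cC(\one,\one)\to\HH^\bullet(A)$ is the map induced by this functor. The bimodule $\Phi(Y\otimes\Gamma_0)$ represents the endofunctor $-\otimes Y$ of $\cC$. Evaluation at $\one$ is therefore a left inverse of the map.

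Let $0\neq x\in\Ext^n_\cC(\one,\one)$. Since $\HH^n(A)$ is dual to $\HH_n(A;A^*)$, some $c$ in the latter space has $\langle x,c\rangle=1$. The Hochschild complex of $U$ over $\mathsf B$ with coefficients in $U^*$ is connective, and $\fm$ starts in degree $N-2$. For $n\le N-2$ the class $c$ thus lifts to $\tilde c\in\HH_n(U/\mathsf B;U^*)$. The pairing $\langle\tilde x,\tilde c\rangle$ has degree zero in $\mathsf B$, so it equals $1$. It still equals $1$ over $K$, and the image of $\tilde x$ is nonzero.
\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
Let $S=A/\operatorname{rad}A$. The algebra $U$ is connective, with finite-dimensional homology in each degree and $H_0(U)=A$. The generators of its minimal bimodule resolution are counted by $S\otimes_US$. It therefore suffices to show that $\Ext_U(S,S)$ is finite-dimensional.

The forgetful functor $\cZ\to\cC$ preserves projectives \cite{EO}, so its right adjoint $I$ is exact. Hence
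\[
\Ext_A(S,S)=\Ext_\cZ\big(\one,I(S\otimes S^*)\big)
\]
is finitely generated over $k[t]$. As in (i), the class $t_i$ acts here through the Hochschild cocycle that it induces on $A$.

The complex $S\otimes_UA=S\otimes_{\mathsf B}k$ has finite-dimensional homology. Consequently
\[
\Ext_U(S,S)=\Ext_A(S\otimes_UA,S)
\]
is finitely generated over $k[t]$, acting through the second argument.

Now use the $A_\infty$-model $A\otimes\mathsf B$ of $U$. Let $\theta_i\colon A\otimes\mathsf B\to\End_k(S)$ be the $k$-linear cochain that extracts the coefficient of $u_i$ and lets it act on $S$. Since $m$ has linear part $\sum u_it_i$, the coboundary of $\theta_i$ is, up to sign, the image of $t_i$. Thus every $t_i$ acts as zero on $\Ext_U(S,S)$, and this space is finite-dimensional.
\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
This is a derived form of Radford's formula for the fourth power of the antipode; compare \cite{FSS}. All constructions in this proof are $\mathsf B$-linear.

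Let $\cD$ be the derived category of dg $\mathsf B$-modules in $\operatorname{Ind}\cC$, and $\cD'$ that of $\Gamma$-bimodules in $\cD$. By lifting idempotents and the graded Nakayama lemma, a bounded below module or bimodule is perfect if its reduction modulo $\fm$ is finitely generated and projective. It is moreover a generator if its reduction is one. This has two consequences.

First, the monoidal functor $\cD\to\cD'$, $X\mapsto X\otimes\Gamma$, defined by the half-braiding, is an equivalence. Indeed, modulo $\fm$ it is the equivalence $X\mapsto Q\otimes X\otimes Q^*$. So it takes $P\otimes\mathsf B$ to a compact generator and induces a quasi-isomorphism on endomorphisms.

Second, $\Gamma$ is perfect in $\cD$, and its two duals are perfect as one-sided $\Gamma$-modules, because projectives and injectives coincide modulo $\fm$. Hence, in the bicategory of algebras and bimodules in $\cD$, every perfect one-sided $\Gamma$-module $M$ has adjoints $M^*$ and ${}^*M$, and these are again perfect.

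There is an invertible object $D\in\cC$ with $\Hom(\one,Y)^*\cong\Hom(Y,D)$, naturally in projective $Y$; see \cite[\S6.4]{EGNO} and \cite{FSS}. This extends to perfect $Y\in\cD$, with the $\mathsf B$-linear dual on the left, and it transfers to $\cD'$. For perfect right $\Gamma$-modules $M$ and $M'$ we can now compute in two ways:
\begin{align*}
\Hom(M,M')^*&\simeq\Hom_\cD(M'\otimes_\Gamma M^*,D)\simeq\Hom(M',D\otimes M^{**}),\\
\Hom(M,M')^*&\simeq\Hom_{\cD'}({}^*M\otimes M',D\otimes\Gamma)\simeq\Hom(M',{}^{**}M\otimes D).
\end{align*}

Let $\lambda$ and $\rho$ be the commuting autoequivalences given by tensoring with $D$ on the left and on the right. The two lines show that the relative Serre functor $\mathsf S$ exists and is an equivalence, and that $\lambda^{-1}\mathsf S$ is inverse to $\rho^{-1}\mathsf S$. A Serre functor commutes with all autoequivalences, so $\mathsf S^2\simeq\lambda\rho$. The object $D$ has finite order, as $\cC$ has finitely many simple objects. Hence $\mathsf S$ has finite order.

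Finally, $U=\End_\Gamma(P\otimes\Gamma)$. So perfect $\Gamma$-modules are the same as perfect $U$-modules, and $\mathsf S$ is represented by $U^*$.
\end{proof}

\section{The Frobenius on Hochschild homology with coefficients}\label{frob}

\subsection{A dimension inequality}\label{setting}

For a ring spectrum $\cA$ and a bimodule $M$, the Tate diagonal induces a Frobenius map
\[
\phi\colon\THH(\cA;M)\to\THH(\cA;M^{\otimes_\cA p})^{tC_p}.
\]
It is natural and lax symmetric monoidal in the pair $(\cA,M)$; see \cite[Ch.~III]{NS} and \cite[\S6]{KMN}. For $M=\cA$, the group $C_p$ acts as a subgroup of the circle.

Let $O$ be a domain that is smooth over $\Z$, let $p$ be an odd prime, and let $\fq$ be a minimal prime of $O$ over $p$. For $0\le j\le d$ put
\[
R'=O[a_1,\dots,a_j]_{(\fq)}[w^{\pm1}]\ \subset\ R=O[a_1,\dots,a_d]_{(\fq)}[w^{\pm1}],\qquad K=R[1/p].
\]
The degree zero parts of $R'$ and $R$ are discrete valuation rings with uniformiser $p$. Let $R^{(1)}$ be the homogeneous localisation of $R'[a_{j+1}^p,\dots,a_d^p]$ at $(p)$, and let $L$ be the periodic field $R^{(1)}/p$. The pair $(R',R)$ gives a map of $\mathbb E_\infty$-rings
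\[
\phi\colon T=\THH(R')\otimes_{R'}R\longrightarrow F=\big(R^{\otimes_{R'}p}\big)^{tC_p}.
\]
There is also the augmentation $T\to R\to K$.

Let us identify $F$. The $p$-th tensor power of $R'[a_{j+1},\dots,a_d]$ is the direct sum of a free $C_p$-module and the fixed subring generated by the $a_i^{\otimes p}$. We identify $a_i^{\otimes p}$ with $a_i^p$. Tate cohomology commutes with inverting invariant elements, and for $g$ of degree zero the class of $g^{\otimes p}$ is $g^p$. It follows that
\[
F\simeq(R^{(1)})^{tC_p},\qquad \pi_*F=L((v)),
\]
where $v$ is the Euler class. More precisely, both spectra map by equivalences to the Tate construction of the ring obtained from $R^{\otimes_{R'}p}$ by localising its fixed subring to $R^{(1)}$. In particular, $\pi_*F$ is a graded field in even degrees.

\begin{lemma}\label{ineq}
For every perfect $T$-module $X$,
\[
\dim_K(X\otimes_TK)\le\dim_F(X\otimes_TF).
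\]
\end{lemma}

\begin{proof}
Choose \'etale coordinates $x=(x_1,\dots,x_e)$ over $\Z$ for the degree zero part of $R'$. Map the spherical polynomial ring $\bS[z,x]$ to $R'$ with $z\mapsto p$, and put
\[
\widetilde T=T\otimes_{\THH(\bS[z,x])}\bS[z,x].
\]
By \cite[Constr.~11.5]{BMS}, applied to each variable, $\phi$ factors through $\widetilde T$.

B\"okstedt periodicity gives $\THH_*(\Z_{(p)}/\bS[z])=\Z_{(p)}[\sigma]$ with $\sigma$ of degree two \cite[Prop.~11.10]{BMS}, \cite{KN}. Also $\widetilde T/\sigma=\HH(R'/\Z[x])\otimes_{R'}R$, whose homotopy is $R\oplus R\,dw$, and these classes lift to $\widetilde T$. Arguing before inverting $w$, where everything is connective, we obtain
\[
\pi_*\widetilde T=\Sigma\oplus\Sigma\xi,\qquad\Sigma=R[\sigma],\quad \xi=dw.
\]
Rationally, $\HH(\Q/\Q[z])=\Q[\sigma]$ is a tensor factor of $\widetilde T$. So $T\to K$ extends to a map $\widetilde T\to F'$, where $F'$ is the graded fraction field of $K[\sigma]$. The ring $\Sigma$ injects into $F'$.

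Next we construct a $\widetilde T$-module $V$ with $\pi_*V=\Sigma$, through which the unit maps to $F$ and $F'$ factor. Start with $V_0=\widetilde T$. Suppose that $V_i$ maps to $F$ and $F'$ and has homotopy $\Sigma\oplus\Sigma\xi_i$, with $\xi_i$ odd. The element $\xi\xi_i\in\Sigma$ vanishes in $F'$, so it is zero. The cofibre $V_{i+1}$ of the map classifying $\xi_i$ therefore has homotopy of the same form. Both maps extend to $V_{i+1}$ because their targets are even. Put $V=\operatorname{colim}V_i$.

Let $\varrho$ be the rank of the finitely generated $\Sigma$-module $\pi_*(X\otimes_TV)$. The natural map
\[
\pi_*(X\otimes_TV)\otimes_\Sigma\pi_*F'\to\pi_*(X\otimes_TF')
\]
is a transformation of homological functors of $X$. It is bijective for $X=T$, hence for all perfect $X$. Thus $\varrho=\dim_K(X\otimes_TK)$.

The kernel $\mathfrak p$ of $\Sigma\to\pi_*F$ is a homogeneous prime containing $p$. So it is $(p)$, or $(p,f)$ for a regular sequence $p,f$. Let $\bar V$ be $V/p$ or $V/(p,f)$ accordingly. Then $\pi_*\bar V=\Sigma/\mathfrak p$, and $V\to F$ factors through $\bar V$.

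Multiplication by $p$ on $\bar V$ is null because $p$ is odd. Multiplication by $f$ on $V/f$ factors through a map of odd degree $V\to V/f$. Such a map is null, since $V$ has even cells and $V/f$ has even homotopy. So $\mathfrak p$ kills $\pi_*(X\otimes_T\bar V)$.

Passing to the cofibre of $p$, and then of $f$, cannot lower the rank, by Nakayama's lemma. Hence $\pi_*(X\otimes_T\bar V)$ has rank at least $\varrho$ over $\Sigma/\mathfrak p$. As above,
\[
\pi_*(X\otimes_T\bar V)\otimes_{\Sigma/\mathfrak p}\pi_*F\to\pi_*(X\otimes_TF)
\]
is bijective, and the lemma follows.
\end{proof}

\begin{lemma}\label{segal}
Let $\cA$ be a proper dg $R$-algebra and $M$ a perfect module over $\cA\otimes_{R'}\cA^\op$. Then $\THH(\cA;M)$ is a perfect $T$-module, and $\phi$ induces an equivalence
\[
\THH(\cA;M)\otimes_TF\simeq\HH(\cA/R';M^{\otimes_\cA p})^{tC_p}.
\]
If $\cA$ and $M$ are retracts of modules with $c_1$ and $c_2$ free cells, over $R$ and $\cA\otimes_{R'}\cA^\op$ respectively, then $\THH(\cA;M)$ is a retract of a $T$-module with $c_1c_2$ free cells.
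\end{lemma}

\begin{proof}
Let $R$ act on $M$ from the left. Then $(\cA,M)$ is a module over the pair $(R',R)$, which gives the module structures and the map. Both sides are exact in $M$. For the right side, this holds because the mixed terms in the $p$-th power of an extension are induced and so have zero Tate construction, as in \cite[Prop.~III.1.1]{NS}.

We may therefore take $M=\cA\otimes_{R'}\cA$. The map of pairs $(R',\cA)\to(\cA,M)$, $x\mapsto x\otimes1$, identifies $\THH(\cA;M)$ with $T\otimes_R\cA$. It identifies the map in question with
\[
\cA\otimes_RF\to(\cA^{\otimes_{R'}p})^{tC_p}.
\]
Both sides are now exact in the underlying $R$-module $\cA$, and the map is an equivalence for the module $R$. The count of cells follows from the same reduction.
\end{proof}

\subsection{Generic smoothness}

\begin{theorem}\label{sard}
Let $O$ be a finitely generated domain whose fraction field $k_0$ has characteristic zero. Let $\cA_1$ be a proper dg algebra over $R_1=O[a_1^{\pm1},\dots,a_d^{\pm1},w^{\pm1}]$. Put
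\[
K_j=k_0(a_1,\dots,a_j)[w^{\pm1}],\qquad K=K_d,\qquad\cA=\cA_1\otimes_{R_1}K.
\]
If $\cA$ is smooth over $K_0$ and $M=\Hom_K(\cA,K)$ is perfect as a left $\cA$-module, then $\cA$ is smooth over $K$.
\end{theorem}

\begin{proof}
Assume that $\cA$ is smooth over $K'=K_j$, and put $a=a_{j+1}$. We show that $\cA$ is smooth over $K'[a^{\pm1}]$. This is the same as smoothness over its localisation $K_{j+1}$, so the theorem follows by induction. Note that $M=M\otimes_\cA\cA$ is perfect over $\cA\otimes_{K'}\cA^\op$.

\smallskip
\emph{Step 1: a numerical criterion.}
We have $\HH(K'[a^{\pm1}]/K')=K'[a^{\pm1}]\otimes C_*(\bT)$ for a circle $\bT$. So $\bT$ acts $K$-linearly on the finite-dimensional complex $W=\HH(\cA/K';M)$, and
\[
W_{h\bT}=\HH(\cA/K'[a^{\pm1}];M).
\]
For any object with a $\bT$-action, write $W_n=W\otimes_\bT S^{2n-1}_+$. For complexes this is, up to shift, the cofibre of $\kappa^n$ on $W^{h\bT}$, where $\kappa$ is the Euler class of $\bT$. Hence
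\[
\lim_{n}\ \tfrac1n\dim_KW_n=r_0,
\]
where $r_0$ is the rank of $\pi_*W^{h\bT}$ over $K[[\kappa]]$.

It suffices to show that $r_0=0$. Indeed, in that case $W^{t\bT}=0$, so $W_{h\bT}$ is finite-dimensional. So is its dual $\HH^\bullet(\cA/K'[a^{\pm1}])$. Let $\Delta$ be the diagonal bimodule over $K'[a^{\pm1}]$. Let $\Delta'$ be the perfect bimodule obtained by base change from the diagonal over $K'$. Then $\Delta=\Delta'_{h\bT}=\operatorname{colim}\Delta'_n$, with triangles
\[
\Delta'_n\to\Delta\xrightarrow{\kappa^n}\Delta[2n].
\]
Thus the endomorphism complex of $\Delta$ is $\kappa$-complete. Being finite-dimensional, it has $\kappa^n=0$ for some $n$. Then $\Delta$ is a retract of the perfect bimodule $\Delta'_n$, as required.

\smallskip
\emph{Step 2: spreading out.}
Put $M_1=\Hom_{R_1}(\cA_1,R_1)$ and $R'_1=O[a_1^{\pm1},\dots,a_j^{\pm1},w^{\pm1}]$. The $\cA_1\otimes_{R'_1}\cA_1^\op$-module $M_1$ becomes perfect on inverting $s\otimes s$ for all nonzero homogeneous $s\in R_1$. By the Neeman--Thomason localisation theorem, some map from a perfect module to $M_1\oplus M_1[1]$ becomes an equivalence under this localisation. Its cone has finitely generated homology over $R_1\otimes_{R'_1}R_1$, so inverting a single $s\otimes s$ suffices.

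Localise $O$ so that it is smooth over $\Z$ and some coefficient of $s$ is a unit. For all large $p$ we are then in the setting of \S\ref{setting}. Lemma~\ref{segal} applies to the base changes $\cA_R$ and $M_R$, with a bound $c$ on the number of cells that does not depend on $p$. Fix such a prime $p>c$ and put
\[
X=\THH(\cA_R;M_R),\qquad Y=\HH(\cA_R/R';M_R^{\otimes p}).
\]

\smallskip
\emph{Step 3: a rank between $r_0$ and $c$.}
The bimodule $M_R$ is central over $R$. So $\phi\colon X\to Y^{tC_p}$ is linear over the Frobenius of $\THH(R)$, and in particular over that of
\[
\THH(\bS[a^{\pm1}])=\bS[\Z\times\bT].
\]
Here $\Z\times\bT$ is the free loop space of a circle. An element $\zeta\in C_p$ acts on it by $(n,y)\mapsto(n,y\zeta^n)$, and the Frobenius is induced by $(n,y)\mapsto(pn,y)$ \cite[Lem.~IV.3.1]{NS}.

Thus the group $(\Z\times\bT)\rtimes C_p$ acts $R^{(1)}$-linearly on $Y$. The generator of $\Z$ acts by $a$, and its $p$-th power is the scalar $b=a^p\in R^{(1)}$. Moreover, the equivalence $X\otimes_TF\simeq Y^{tC_p}$ is $\bT$-equivariant. The module $X_n$ is built from $n$ shifts of $X$, so Lemma~\ref{ineq} gives
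\begin{equation}\label{sandwich}
\dim_KW_n\le\dim_F(Y_n)^{tC_p}\le cn .
\end{equation}

The module $Y^{h(\bT\times C_p)}$ over $R^{(1)}[[\kappa,v]]$ is $(\kappa,v)$-complete. Its reduction modulo $(\kappa,v)$ is built from two copies of $Y$, which is perfect over $R^{(1)}$. Its homotopy is therefore finitely generated. Inverting $v$ turns $C_p$-fixed points into the Tate construction and kills $p$. Hence
\[
\Xi=\pi_*Y^{h(\bT\times C_p)}[v^{-1}]
\]
is finitely generated over $L[[\kappa,v]][v^{-1}]$. Let $r$ be its rank. Up to shift, $(Y_n)^{tC_p}$ is the cofibre of $\kappa^n$ on $Y^{h(\bT\times C_p)}[v^{-1}]$. Its dimension thus differs from $rn$ by a bounded amount, and \eqref{sandwich} gives
\[
r_0\le r\le c<p.
\]

\smallskip
\emph{Step 4: $p$ divides $r$.}
Conjugation by the generator of $\Z$ preserves $\bT\times C_p$ and acts on it by $(y,\zeta)\mapsto(y\zeta^{\pm1},\zeta)$. So $a$ acts on $\Xi$, semilinearly for the automorphism
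\[
\tau(\kappa)=\kappa\pm v,\qquad\tau(v)=v
\]
of order $p$. The $p$-th power of this operator is multiplication by $b$.

Use $w$ to put $\kappa$ and $v$ in degree zero, and let $L^\circ$ be the degree zero part of $L$. Let $\Theta$ be the $r\times r$ matrix of $a$ on $\Xi_0\oplus\Xi_1$ over the fraction field of $L^\circ[[\kappa,v]]$. Taking determinants gives
\[
\prod_{i=0}^{p-1}\tau^i(\det\Theta)=b^r .
\]
The automorphism $\tau$ preserves the $v$-adic valuation and is trivial on the residue field $L^\circ((\kappa))$. So $\det\Theta$ has valuation zero, and $b^r$ is a $p$-th power in $L^\circ((\kappa))$, hence in $L^\circ$. But $b$ is not a $p$-th power in $L^\circ$, since $a\notin L^\circ$. Therefore $p$ divides $r$.

Together with Step 3 this gives $r=0$, and so $r_0=0$.
\end{proof}

\subsection{Degeneration}

\begin{theorem}\label{degen}
Let $\cB$ be a smooth and proper dg algebra over a periodic field $K$ of characteristic zero. Then $(C_\bullet(\cB/K)[[v]],\,b+vB)$ is homotopy equivalent, over $K[[v]]$, to $\HH_\bullet(\cB/K)[[v]]$ with zero differential.
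\end{theorem}

\begin{proof}
Smooth and proper algebras descend along filtered colimits of the base \cite{To}, \cite[Ch.~11]{Lu}. So $\cB$ comes from a smooth and proper algebra over $O[w^{\pm1}]$, for a finitely generated subring $O\subset K$ in degree zero. After localising, $O$ is smooth over $\Z$ and the Hochschild homology is free, say of rank $h$.

By homological perturbation, the negative cyclic complex is equivalent to a free module of rank $h$ over $O[w^{\pm1}][[v]]$, with a differential $\partial$ divisible by $v$. For almost all $p$, a chosen nonzero minor of maximal size stays nonzero modulo $\fq$. So reduction modulo $\fq$ preserves the rank of $\partial$.

The $C_p$-Tate construction of a complex with circle action is its periodic cyclic complex modulo $p$ \cite[Lem.~IV.4.12]{NS}. Lemmas~\ref{ineq} and~\ref{segal}, with $d=0$ and the diagonal bimodule, therefore give
\[
h\le h-2\operatorname{rank}\partial .
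\]
Hence $\partial=0$.
\end{proof}

\section{The noncommutative calculus and the vanishing of the bracket}\label{calc}

In this section, $K$ is a periodic field of characteristic zero, and Hochschild complexes are taken over $K$.

\subsection{The Cartan calculus of a smooth and proper algebra}

\begin{lemma}\label{cartan}
Let $\cB$ be smooth and proper over $K$, and let $\mathfrak h\to\fd=C^\bullet(\cB)[1]$ be a dg Lie morphism. If $H(\mathfrak h)$ acts faithfully on $\HH_\bullet(\cB)$ by contraction, then $\mathfrak h$ is homotopy abelian.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the dg Lie algebra of $K[[v]]$-linear endomorphisms of the negative cyclic complex of $\cB$. We use the Cartan homotopy formulas in the coherent form due to Daletski\u{\i} and Tsygan \cite{DaTs}; see also \cite{DoTaTs}. For an odd variable $\epsilon$, there is a $K[v]$-linear $L_\infty$-morphism
\[
\big(\fd[\epsilon,v],\ \delta+v\,\partial/\partial\epsilon\big)\longrightarrow\mathcal E .
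\]
Up to sign, its linear part is $\varphi\mapsto\mathcal L_\varphi$ and $\epsilon\varphi\mapsto\iota_\varphi+v\mathcal S_\varphi$.

After inverting $v$, the source is acyclic. We thus obtain an $L_\infty$-morphism from $\fd$ to the homotopy fibre of $\mathcal E\to\mathcal E[v^{-1}]$. A cocycle $\varphi$ is the boundary of $v^{-1}\epsilon\varphi$. So its image in the cohomology of the fibre, which is $H(\mathcal E[v^{-1}]/\mathcal E)$ up to shift, is $\pm v^{-1}\iota_\varphi$.

By Theorem~\ref{degen}, $H(\mathcal E)=\End_K(\HH_\bullet(\cB))[[v]]$, and this injects into $H(\mathcal E[v^{-1}])$. The fibre is therefore homotopy abelian by Lemma~\ref{abelian}(2). By hypothesis $H(\mathfrak h)$ injects into its cohomology, so Lemma~\ref{abelian}(1) applies.
\end{proof}

\begin{prop}\label{btt}
Let $\cA$ be smooth and proper over $K$, and assume that the bimodule $\cA^*$ has finite order. Then $C^\bullet(\cA)[1]$ is homotopy abelian.
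\end{prop}

\begin{proof}
Let $n$ be the order. The Serre functor gives a homomorphism from $\Z/n$ to $\pi_0$ of the space of $K$-linear autoequivalences of $\operatorname{Perf}\cA$. The obstructions to a coherent action lie in $H^{i+2}(\Z/n,\pi_i)$ for $i\geq1$.

Inflation to $\mathsf G=\Z/n^2$ kills $H^3(\Z/n,\pi_1)$. Indeed, each class is the product of the periodicity class with a class in $H^1$. The former inflates to a multiple of $n$, and the latter is killed by $n$. The remaining obstructions vanish, because $\pi_i=\HH^{1-i}(\cA)$ is a rational vector space for $i\ge2$.

So $\mathsf G$ acts coherently. Rectify this to a strict action on a dg category, and take the endomorphism algebra of the sum of the translates of a generator. The Hochschild dg Lie algebra is Morita invariant \cite[\S5.4]{Ke}. We may thus assume that $\mathsf G$ acts on $\cA$ by automorphisms, and that $\cA g\simeq\cA^*$ as bimodules for a generator $g$ of $\mathsf G$.

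The crossed product $\cB=\cA\rtimes\mathsf G$ is smooth and proper. The formula
\[
\hat\varphi(x_1g_1,\dots,x_qg_q)=\varphi(x_1,\,g_1x_2,\,\dots,\,g_1\cdots g_{q-1}x_q)\,g_1\cdots g_q
\]
defines a dg Lie morphism $C^\bullet(\cA)^{\mathsf G}[1]\to C^\bullet(\cB)[1]$. The decomposition
\[
\HH_\bullet(\cB)=\bigoplus_{h\in\mathsf G}\HH_\bullet(\cA;\cA h)_{\mathsf G}
\]
is compatible with contraction by invariant cochains, and $h$ acts trivially on $\HH_\bullet(\cA;\cA h)$ \cite{GeJo}. Taking $h=g$, we see that $\mathsf G$ acts trivially on $\HH_\bullet(\cA;\cA^*)$ and that this space is a summand of $\HH_\bullet(\cB)$.

The dual of $\HH_\bullet(\cA;\cA^*)$ is $\HH^\bullet(\cA)$, so contraction on it is faithful. Contraction is also equivariant. Hence $\mathsf G$ acts trivially on $\HH^\bullet(\cA)$, and $C^\bullet(\cA)^{\mathsf G}\to C^\bullet(\cA)$ is a quasi-isomorphism. Now apply Lemma~\ref{cartan} to $\mathfrak h=C^\bullet(\cA)^{\mathsf G}[1]$.
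\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $0\ne x\in\Ext^n_\cC(\one,\one)$. Carry out the construction of \S\ref{deform} with $N\ge n+2$, and put
\[
K=k(a_1,\dots,a_d)[w^{\pm1}],\qquad u_i\mapsto a_iw^{N/2-1},\qquad\cA=U\otimes_{\mathsf B}K .
\]
The algebra $\cA$ is proper over $K$. By Proposition~\ref{propU}(iii), the bimodule $\cA^*$ has finite order.

Let $U_O$ be the integral form of $U$, and $k_0$ the fraction field of $O$. Smoothness and perfectness descend along field extensions (see \cite{LuSch}). By Proposition~\ref{propU}(ii) and (iii), $U_O\otimes_Ok_0$ is thus smooth over $k_0$, and its dual over $k_0[u]$ is perfect as a left module.

The algebra
\[
U_O\otimes_{O[u]}k_0(a_1,\dots,a_d)[w^{\pm1}]
\]
is a central localisation of $(U_O\otimes_Ok_0)[w^{\pm1}]$. So it is smooth over $k_0[w^{\pm1}]$. By Theorem~\ref{sard}, it is smooth over $k_0(a_1,\dots,a_d)[w^{\pm1}]$. Base change shows that $\cA$ is smooth over $K$.

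Proposition~\ref{btt} now says that $C^\bullet(\cA/K)[1]$ is homotopy abelian. By Proposition~\ref{propU}(i), the class $x$ has nonzero image under the dg Lie morphism $\fg_\Lambda\to C^\bullet(\cA/K)[1]$. Since $x$ was arbitrary, Lemma~\ref{abelian}(1) shows that $\fg_\Lambda$ is homotopy abelian. \qed

\section{Example: Hopf algebras and their cocycles}\label{hopf}

\begin{proof}[Proof of Corollary~\ref{corhopf}]
The module categories of $H$ and $H^*$ are Morita equivalent, so the hypothesis is invariant under $H\leftrightarrow H^*$. Part (1) follows from Theorem~\ref{main} and Example~\ref{hopfmodel}. Drinfeld twists of $H$ are $2$-cocycles on $H^*$, so it is enough to consider cocycles.

A Hopf $2$-cocycle, not necessarily normalised, is a convolution invertible element $\sigma\in\cO_H(2)$ with
\[
\sigma\circ_1\sigma=\sigma\circ_2\sigma .
\]
These form an affine scheme of finite type. A $k$-point $\sigma$ is the product of a Galois object ${}_\sigma H$. This algebra in $H$-comodules is a model of the category of modules over the cocycle deformation $H^\sigma$. Its operad is $\cO_H$ with multiplication $\sigma$, and the centre does not depend on $\sigma$. By Theorem~\ref{main}, the associated dg Lie algebra is homotopy abelian. The same holds for its non-normalised version $\fg_\sigma$, which is quasi-isomorphic to it.

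The formal neighbourhood of $\sigma$ represents the Maurer--Cartan functor of $\fg_\sigma$. Obstruction classes are preserved by quasi-isomorphisms and vanish for an abelian dg Lie algebra. So this functor is formally smooth, which proves (2).

Let $\mu$ be a Maurer--Cartan element of $\fg_\sigma$ over an Artinian local $k$-algebra $R$. Quasi-isomorphisms also preserve twisted complexes. Hence $(\fg_\sigma\otimes R,\ \delta+\{\mu,-\})$ is quasi-isomorphic to $H(\fg_\sigma)\otimes R$ with zero differential. It follows that each differential of the universal cochain complex over the scheme of cocycles has constant rank near $\sigma$. The fibre of this complex at $\sigma'$ computes $\Ext_{H^{\sigma'}}(k,k)$, which proves (3).
\end{proof}

\end{document}
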